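# Isolated mass shells for $\Phi^4_3$ in the whole massive symmetric phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\Phi^4_3$ quantum field theory has an isolated one-particle mass shell as soon as its two-point function decays exponentially, with no restriction on the coupling. If $m$ is the decay rate, the mass spectrum below $2m$ is discrete and has finite multiplicity. Ornstein–Zernike asymptotics and the existence of Haag–Ruelle scattering states follow. The proof rests on a commutator estimate for a parameter-dependent family of conditional covariances.

**Contents**

1. Introduction
2. Estimates on the lattice propagators
3. Commutator estimates and localization
4. Two excitations decay twice as fast
5. Euclidean invariance and the mass spectrum

A. The propagator at large mass

## 1 – Introduction

A quantum field theory describes particles when its mass operator has eigenvalues, and the Haag–Ruelle construction of scattering states [Ru] asks that they be isolated. For the $\Phi^4_3$ theory at weak coupling, a mass gap was proved by Feldman & Osterwalder [FO] and Magnen & Sénéor [MS], and the isolation of the lowest mass by Burnap [Bu]. The theory itself exists at every coupling [Pa, GH]. To our knowledge, it has remained open since the 70s whether the one-particle shell stays isolated when the coupling is large compared with the mass. We prove that it does.

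*§1 – The $\Phi^4_3$ measures on $\mathbb R^3$.* For $\varepsilon\in2^{-\mathbb N}$ and $L\in\mathbb N$, set $\Lambda=\varepsilon\mathbb Z^3/L\mathbb Z^3$. Write $\int$ for $\varepsilon^3\sum_\Lambda$ and $\Delta$ for the lattice Laplacian. Given $\lambda>0$ and $\mu\in\mathbb R$, define

$$
\nu^\mu_{\varepsilon,L}(d\varphi)\propto\exp\Big(-\int \tfrac12\varphi(-\Delta\varphi)+\tfrac12\big(\mu-3\lambda c_\varepsilon+6\lambda^2c'_\varepsilon\big)\varphi^2+\tfrac\lambda4\varphi^4\Big)d\varphi .
$$

Here $c_\varepsilon$ is the value at $0$ of the Green function of $1-\Delta$ on $\varepsilon\mathbb Z^3$, and $c'_\varepsilon$ is the integral of its cube.

A *$\Phi^4_3$ measure on $\mathbb R^3$* is any limit point $\nu$, in the sense of Schwinger functions, obtained by sending first $\varepsilon$ to $0$ and then $L$ to $\infty$. We fix one, together with a diagonal sequence $\nu_n=\nu^\mu_{\varepsilon_n,L_n}$ converging to it. The two-point function of $\nu$ is a positive measure $G_\infty$ in the difference variable. Set

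$$
m:=\sup\Big\{a\ge0:\ \int e^{a|x_1|}\,G_\infty(dx)<\infty\Big\},\qquad \sup\emptyset:=0 .
$$

The *massive symmetric phase* is the region where $m>0$. It contains all large $\mu$. The mass tends to $0$ at the critical point [MR], so $\lambda/m$ is unbounded in this phase.

*§2 – The mass spectrum.* Our main result reads as follows.

**Theorem 1.1 –** *Assume $m>0$. Then $\nu$ is invariant under isometries and satisfies the Osterwalder–Schrader axioms. The associated Wightman theory has the following properties.*

*(a) The vacuum is unique, and on its orthogonal complement the mass spectrum starts at $m<\infty$.*

*(b) For every $E<2m$, the states with mass in $(0,E]$ form a finite sum of irreducible representations of the Poincaré group.*

*In particular, $m$ is an isolated eigenvalue of the mass operator.*

**Corollary 1.2 –** *If $m>0$, there are $Z>0$ and $m'>m$ such that, as the Euclidean norm $r$ of $x$ tends to infinity,*

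$$
G_\infty(x)=Z\,\frac{e^{-mr}}{4\pi r}+O(e^{-m'r}).
$$

*The field creates particles of mass $m$ from the vacuum, and the Haag–Ruelle scattering states of these particles exist.*

We do not prove that the shell of mass $m$ has multiplicity one, nor that $(m,2m)$ contains no other mass.

*§3 – Commutators with a large parameter.* The theorem comes from a lattice estimate that is uniform in the mesh and in the volume. We take $x_1$ as time and call the sets $\{x_1=\text{const}\}$ *slices*.

**Theorem 1.3 –** *Fix $0<a<m$. There is a constant $K$ such that for every even integer $t\ge2$ one can find $N\in\mathbb N$ with the following property. For $n$ large there is a linear map $\mathcal L$, from the square integrable functions of the slice $\{x_1=0\}$ into $(\mathbb R^N)^{\mathbb Z^2/L_n\mathbb Z^2}$, which commutes with the integer translations of $(x_2,x_3)$ and satisfies*

$$
|\operatorname{Cov}_{\nu_n}(F,F')|\le Ke^{-2at}\,\|F\|_{L^2(\nu_n)}\|F'\|_{L^2(\nu_n)}
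$$

*whenever $\mathcal LF=0$ and $F'$ is a function of the slice $\{x_1=t\}$.*

Informally, $\mathcal LF$ records the part of $F$ made of a single localized excitation. What remains contains two distant excitations, and each of them costs a factor $e^{-at}$.

The analytic mechanism has some resemblance to that of Bailleul, Dang, Ferdinand & Tô [BDFT]. They treat the heat kernel as a parameter-dependent family of operators and control propagators by scaling bounds in position space. They then use that a commutator with a multiplication operator is better behaved than the operator itself, which lets them localize with cut-offs (Sections 2.5, 3.4 and 4 there).

We work with the covariances $\Gamma_S$ of the field conditioned on a noisy observation of strength $S$. These operators are random and not translation invariant, but they obey the scaling bounds of $(S-\Delta)^{-1}$. Their double commutator with a cut-off has size $S^{-2}$ instead of $S^{-1}$. This gain turns an arbitrary $L^2$ function of a slice into a smooth, exponentially localized function of the observation. A change of variables then turns the observation into white noise, where excitations can be counted with Hermite polynomials.

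The work is organised as follows. Section 2 gathers estimates on propagators. Section 3 proves the commutator estimate, and Section 4 deduces Theorem 1.3. Theorem 1.1 and Corollary 1.2 are proved in Section 5. Appendix A contains the proof of the scaling bounds.

**Related works.**

- The isolation of the mass shell was first obtained for weakly coupled $P(\varphi)_2$ by Glimm, Jaffe & Spencer [GJS], by a cluster expansion. Beyond weak coupling, Glimm & Jaffe [GJ1] showed that the two-point function has an atom at the bottom of its spectrum for almost every value of the mass, without isolation. Spencer [Sp] excluded even bound states. Barashkov & Gunaratnam [BG] recently proved that the $\Phi^4_3$ Hamiltonian has discrete spectrum in finite spatial volume.
- Campanino, Ioffe & Velenik [CIV] developed Ornstein–Zernike theory for the Ising model at all temperatures above the critical one. Their renewal argument takes place on a fixed lattice. The link between singly localized states and discrete masses goes back to Enss [En].
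- We rely on the correlation inequality of Ding, Song & Sun [DSS]; see [ABBD, Ho] for recent proofs. Bauerschmidt & Dagallier [BD] first combined it with the skeleton inequalities of [BFS] along the Polchinski flow. We use that flow in the form of Eldan's stochastic localization [El]. Our change of variables is the map of Kim & Milman [KM], used for field theories by Shenfeld [Sh].

*Notation – We write $|x|$ for the sup-norm distance from $x$ to $0$, and $d$ for the associated distance. Operators on $L^2(\Lambda)$ are identified with their kernels, and inequalities between kernels are pointwise. Gradients and white noises refer to $L^2(\Lambda)$, and $\varphi(f)=\int f\varphi$. For a random element $X$ of a Hilbert space, $[\![X]\!]^2:=\mathbb E\|X\|^2$. The constants in $\lesssim$ may depend on $\nu$ and on the exponential rates in use, but never on $n$, $S$ or $t$. We assume $m>0$ and $n$ large throughout.*

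## 2 – Estimates on the lattice propagators

We recall the correlation inequalities that we need in Section 2.1. Section 2.2 gives decay estimates, and Section 2.3 a compactness estimate.

### 2.1 – Correlation inequalities.

A *tilt* of $\nu_n$ is a probability measure

$$
\pi\propto\exp\Big(\int h\varphi-\frac12\int V\varphi^2\Big)\nu_n ,\qquad V\ge0,\quad h\text{ arbitrary},
$$

possibly conditioned on the values of $\varphi$ on a subset of $\Lambda$. We denote its covariance kernel by $\Gamma_\pi$. When $h=0$ and there is no conditioning, we write $G^V$ instead. For a constant $V=S$ this is a convolution kernel $G_S$, and we set $G:=G_0$. We use the following known facts.

**(F1)** If $|\nabla A|\le f$ and $|\nabla B|\le g$ pointwise, with $f,g$ deterministic, then $|\operatorname{Cov}_\pi(A,B)|\le\langle f,\Gamma_\pi g\rangle$. This is the FKG inequality applied to $\varphi(f)\pm A$ and $\varphi(g)\pm B$, as in [Ne].

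**(F2)** One has $0\le\Gamma_\pi\le G^V\le G^{V'}$ whenever $0\le V'\le V$. This combines the FKG and Griffiths inequalities with [DSS, Corollary 1.3]; see [BD, Section 2] for $\varphi^4$ spins. In particular,

$$
\log\mathbb E_{\nu_n}e^{\varphi(f)}\le\tfrac12\langle|f|,G|f|\rangle .
$$

**(F3)** For $h=0$, constant $V$, no conditioning and $\int f=0$, Gaussian domination [FSS] gives

$$
\log\mathbb E_\pi e^{\varphi(f)}\le\tfrac12\langle f,(-\Delta)^{-1}f\rangle .
$$

Tilts are stable under noisy observations. Let $\varphi\sim\pi$, let $\zeta$ be an independent white noise, and set $y=\sqrt W\varphi+\zeta$ for a function $W\ge0$. Given $y$, the field is distributed according to the tilt with parameters $V+W$ and $h+\sqrt Wy$. Moreover,

$$
\nabla_y\,\mathbb E[A\,|\,y]=\sqrt W\operatorname{Cov}(A,\varphi\,|\,y).\tag{2.1}
$$

**Lemma 2.1 –** *For every tilt $\pi$ and every $W\ge0$,*

$$
\Gamma_\pi\le G^{V+W}+G^{V+W}\,W\,\Gamma_\pi .
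$$

**Proof –** Write

$$
\Gamma_\pi(x,x')=\mathbb E\operatorname{Cov}\big(\varphi(x),\varphi(x')\,|\,y\big)+\operatorname{Cov}\big(\mathbb E[\varphi(x)|y],\varphi(x')\big).
$$

The first term is at most $G^{V+W}(x,x')$ by (F2). In the second term we may average $\mathbb E[\varphi(x)|y]$ over $\zeta$. By (2.1) and (F2), the result is a function of $\varphi$ whose gradient is bounded by $G^{V+W}(x,\cdot)W$. We conclude with (F1). $\rhd$

### 2.2 – Scaling bounds and uniform decay.

Set $C_S:=(S-\Delta)^{-1}$. The next statement is proved in Appendix A.

**Proposition 2.2 –** *For every $\kappa>0$ there is $T_\kappa\ge1$ such that, for $S\ge T_\kappa$ and uniformly in $\varepsilon$ and $L$,*

$$
\int|G_S-C_S|\,(1+\sqrt S|x|)^2e^{\kappa|x|}\lesssim S^{-3/2},\qquad
\|G_S-C_S\|_\infty\lesssim1,\qquad
\|\Delta(G_S-C_S)\|_2\lesssim S^{1/4}.
$$

*As a consequence,*

$$
\|G_S\|_1-S^{-1}\lesssim S^{-3/2},\qquad \int G_Se^{\kappa|x|}\lesssim S^{-1},\qquad\int G_S|x|^2e^{\kappa|x|}\lesssim S^{-2}.\tag{2.2}
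$$

We now show that the lattice propagators decay at any rate smaller than the continuum mass. The argument is a version of Simon's finite size criterion [Si], with a large mass in place of a wall.

**Proposition 2.3 –** *For every $a<m$ one has $\int Ge^{a|x|}\lesssim1$. Moreover, $\|G\|_2\lesssim1$ and $G(0)-G_T(0)\lesssim1$ for any fixed large $T$.*

**Proof –** Pick $a<a'<m$ and set $Q_R=\{|x|\le R\}$. By cubic symmetry, $\int e^{a'|x|}dG_\infty$ is finite. Hence

$$
\int_{Q_R}Ge^{a'|x|}\le K_1\qquad\text{for }n\ge n(R),
$$

with $K_1$ independent of $R$.

Take $T=T_{a'}$, $W=T\mathbf 1_{Q_R^c}$ and $u=G^W(0,\cdot)$. Apply Lemma 2.1 first to the tilt with potential $W$, adding $T\mathbf 1_{Q_R}$, and then to $\nu_n$, adding $W$. This gives

$$
u\le G_T+T\,G_T*(\mathbf 1_{Q_R}G),\qquad G\le u+(Wu)*G .
$$

The first inequality and (2.2) yield $\int ue^{a'|x|}\le K_2$, with $K_2$ independent of $R$. So, for $R$ large,

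$$
\int Wue^{a|x|}\le TK_2e^{-(a'-a)R}\le\tfrac12 .
$$

The second inequality then gives $\int Ge^{a|x|}\le2K_2$.

Finally, Lemma 2.1 gives $G\le G_T+TG_T*G$. Therefore $\|G\|_2\le\|G_T\|_2(1+T\|G\|_1)$ and $G(0)-G_T(0)\le T\|G_T\|_2\|G\|_2$. The norm $\|G_T\|_2$ is bounded by Proposition 2.2. $\rhd$

### 2.3 – A compactness estimate.

For a dyadic $\delta\in[\varepsilon,1]$, tile $\Lambda$ by the half-open cubes of the grid $\delta\mathbb Z^3$. Let $\Pi_\delta$ be the operator that averages over each cube.

**Lemma 2.4 –** *Uniformly over all tilts, $\|(1-\Pi_\delta)\Gamma_\pi\|_{L^2\to L^2}\lesssim\delta^{1/3}$.*

**Proof –** For $S$ large, set $B=(1-SC_S)\Gamma_\pi$. By Lemma 2.1 and (F2),

$$
B\le G_S+S|G_S-C_S|*G .
$$

The right-hand side has $L^1$ norm $O(S^{-1/2})$. Since $\int B(x,x')\,dx=0$, we get $\int|B(x,x')|\,dx\lesssim S^{-1/2}$. We also have $\int|B(x,x')|\,dx'\le2\|G\|_1$. The Schur test gives $\|B\|\lesssim S^{-1/4}$.

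The Poincaré inequality on cubes gives $\|(1-\Pi_\delta)SC_S\|\lesssim\delta\sqrt S$. Take $S=\delta^{-4/3}$. $\rhd$

## 3 – Commutator estimates and localization

The goal of this section is to replace a function of a slice, of which we only know the $L^2$ norm, by a smooth function with exponentially localized derivatives. The commutator estimate is proved in Section 3.1, and the replacement is made in Section 3.3.

### 3.1 – Commuting a cut-off with the conditional covariance.

Let $\pi$ be $\nu_n$, possibly conditioned on the values of $\varphi$ on a subset. For $\varphi\sim\pi$ and an independent standard Brownian motion $B$ in $L^2(\Lambda)$, set $h_S=S\varphi+B_S$. The law of $\varphi$ given $(h_r)_{r\le S}$ is the tilt with $V=S$ and $h=h_S$. Its covariance $\Gamma_S$ satisfies $0\le\Gamma_S\le G_S$.

For $F\in L^2(\pi)$, set

$$
u_S:=\operatorname{Cov}(F,\varphi\,|\,h_S)\in L^2(\Lambda).
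$$

The filtering equation reads $d\,\mathbb E[F|h_S]=\langle u_S,d\widetilde B_S\rangle$, where $\widetilde B$ is the innovation Brownian motion. With $u'$ associated in the same way to $F'$, it gives

$$
\mathbb E\operatorname{Cov}(F,F'\,|\,h_{S_0})=\int_{S_0}^\infty\mathbb E\langle u_S,u'_S\rangle\,dS .\tag{3.1}
$$

Applying Itô's formula to $u_S=\mathbb E[F\varphi|h_S]-\mathbb E[F|h_S]\,\mathbb E[\varphi|h_S]$, we also get

$$
du_S=-\Gamma_Su_S\,dS+d(\text{martingale}).\tag{3.2}
$$

**Proposition 3.1 –** *Let $\kappa>0$. Take either $S_0=T_\kappa$, or $S_0=0$ if $\kappa<m$. If $F$ depends only on the values of $\varphi$ on a set $X$, then*

$$
(1+S)^2\,[\![(e^{\kappa d(\cdot,X)}-1)u_S]\!]^2\lesssim\operatorname{Var}F\qquad(S\ge S_0).\tag{3.3}
$$

*If in addition $F'$ depends only on a set $X'$ with $d(X,X')\ge r\ge1$, then*

$$
|\mathbb E\operatorname{Cov}(F,F'\,|\,h_{S_0})|\lesssim e^{-\kappa r/2}\sqrt{\operatorname{Var}F\operatorname{Var}F'} .\tag{3.4}
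$$

**Proof –** We have $\|u_S\|^2\le\|G\|_1\operatorname{Var}(F|h_S)$. By density we may therefore assume that $F$ is bounded and has a bounded gradient. Set $w=e^{\kappa d(\cdot,X)}$, $\chi=w-1$ and $Y(S)=[\![\chi u_S]\!]^2$. By (3.2),

$$
-Y'(S)\le2\,\mathbb E\langle\chi^2u_S,\Gamma_Su_S\rangle .
$$

Since $\Gamma_S$ is symmetric, we have the IMS identity

$$
\langle\chi^2u,\Gamma_Su\rangle=\langle\chi u,\Gamma_S\chi u\rangle+\tfrac12\big\langle u,[\chi,[\chi,\Gamma_S]]u\big\rangle .
$$

The double commutator has kernel $(\chi(x)-\chi(x'))^2\,\Gamma_S(x,x')$. Using $4\sinh^2(s/2)\le s^2e^{|s|}$, we bound it by

$$
\kappa^2\,w(x)w(x')\,|x-x'|^2e^{\kappa|x-x'|}G_S(x-x').
$$

We now use the Schur test and (2.2). When $S\le T_\kappa$, we use $G_S\le G$ and Proposition 2.3 instead. Since $w=\chi+1$, we obtain

$$
-Y'\le\Big(\frac2{1+S}+\frac K{(1+S)^{3/2}}\Big)Y+\frac K{(1+S)^2}[\![u_S]\!]^2 .
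$$

The function $Z=(1+S)^2Y$ thus satisfies

$$
-Z'\le K(1+S)^{-3/2}Z+K[\![u_S]\!]^2 .
$$

Let us check that $Z$ vanishes at infinity. By (F1), $|u_S|\le c_F\,G_S\mathbf 1_X$. On a fixed lattice, (2.2) gives $G_S(x)=O(S^{-2})$ for $x\neq0$. As $\chi=0$ on $X$, we get $Z(S)=O(S^{-2})$. The backward Grönwall lemma and (3.1) now give

$$
Z(S)\lesssim\int_0^\infty[\![u_r]\!]^2dr=\operatorname{Var}F .
$$

This proves (3.3).

Let $\chi'$ be the cut-off associated with $X'$. Then $\chi+\chi'\ge e^{\kappa r/2}-1$ everywhere, so

$$
|\mathbb E\langle u_S,u'_S\rangle|\lesssim e^{-\kappa r/2}\big([\![\chi u_S]\!]\,[\![u'_S]\!]+[\![u_S]\!]\,[\![\chi'u'_S]\!]\big).
$$

Integrate in $S$ and use the Cauchy–Schwarz inequality, (3.1) and (3.3) to get (3.4). $\rhd$

### 3.2 – Recollection on Gaussian analysis.

Let $\xi$ be a standard Gaussian vector, with coordinates $\xi_i$ in some orthonormal basis. Write $D$ for the gradient, $\mathcal N$ for the number operator, and $X_\alpha$ for the normalized Hermite coefficients of a function $X(\xi)$. Since $[\![\partial_iX]\!]^2=\sum_\alpha\alpha_iX_\alpha^2$, we have, for any set $I$ of coordinates,

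$$
\sum_{\alpha:\ \alpha_i\ge1\text{ for some }i\in I}|X_\alpha||X'_\alpha|\le\sum_{i\in I}[\![\partial_iX]\!]\,[\![\partial_iX']\!].\tag{3.5}
$$

For bounded $U$ and $\sigma>0$, we also have

$$
\|De^{-\sigma\mathcal N}U\|\le\frac{\sup|U|}{\sqrt\sigma},\qquad
\big|\mathbb E[(U-e^{-\sigma\mathcal N}U)X]\big|\le2\sqrt\sigma\,\sup|U|\;\mathbb E\|DX\| .\tag{3.6}
$$

The first bound follows from Mehler's formula. The second, due to Ledoux [Le], follows from the first because the expectation equals $\int_0^\sigma\mathbb E\langle De^{-r\mathcal N}U,DX\rangle\,dr$.

### 3.3 – Smooth representatives.

Fix $0<a<m$, set $T=T_{4a}$, and assume $L\ge8t$. Let $w=e^{a\,d(\cdot,\{x_1=0\})}$ and $w'=e^{a\,d(\cdot,\{x_1=t\})}$, so that

$$
w,w'\ge1,\qquad ww'\ge e^{at}.
$$

Let $\varphi\sim\nu_n$, and set $z=\sqrt{2T}\varphi+\zeta$ for an independent white noise $\zeta$.

**Lemma 3.2 –** *There is a linear map $F\mapsto\widetilde F$, from $L^2(\nu_n)$ to smooth functions of $z$, which commutes with translations and has the following property. If $F$ and $F'$ have norm one and depend on the slices $\{x_1=0\}$ and $\{x_1=t\}$ respectively, then*

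$$
\big|\operatorname{Cov}(F,F')-\operatorname{Cov}(\widetilde F(z),\widetilde F'(z))\big|\lesssim e^{-2at},\tag{3.7}
$$

$$
[\![w^4\,\nabla\widetilde F(z)]\!]+[\![(w\otimes w)\,\nabla^2\widetilde F(z)]\!]\lesssim1 .\tag{3.8}
$$

*The Hessian is measured in $L^2(\Lambda^2)$. The bound (3.8) also holds for $\widetilde F'$, with the weight $w'$.*

**Proof –** Let $\zeta'$ be another independent white noise and set $y=(z+\zeta')/\sqrt2$. The pair $(\varphi,y)$ has the law of $(\varphi,h_T/\sqrt T)$. Define

$$
F_1(y)=\mathbb E[F\,|\,y],\qquad\widetilde F(z)=\mathbb E[F_1(y)\,|\,z].
$$

Apply Proposition 3.1 with $\kappa=4a$. Together with (2.1) and $[\![u_T]\!]\lesssim1$, it gives

$$
[\![w^4\nabla F_1]\!]\lesssim1,\qquad|\operatorname{Cov}(F,F')-\operatorname{Cov}(F_1,F_1')|\lesssim e^{-2at}.
$$

Next, apply (3.5) to $\zeta'$ in the basis of lattice sites. This yields

$$
|\mathbb E\operatorname{Cov}(F_1,F_1'\,|\,z)|\le\int[\![\nabla_xF_1]\!]\,[\![\nabla_xF_1']\!]\,dx\lesssim e^{-4at},
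$$

and (3.7) follows.

The gradient bound in (3.8) follows from Jensen's inequality. Gaussian integration by parts gives

$$
\nabla^2\widetilde F(x,x')=2^{-1/2}\,\mathbb E[\nabla_xF_1\,\zeta'(x')\,|\,z].
$$

By Bessel's inequality, $[\![(w^4\otimes1)\nabla^2\widetilde F]\!]\lesssim1$. The Hessian is symmetric and $w(x)w(x')\le w(x)^4+w(x')^4$, which proves (3.8). $\rhd$

## 4 – Two excitations decay twice as fast

We express $z$ as a function of white noise in Section 4.1, and prove Theorem 1.3 in Section 4.2.

### 4.1 – A change of variables.

**Lemma 4.1 –** *There is a smooth map $\Psi$ of $L^2(\Lambda)$, commuting with translations, which sends a white noise $\xi$ to a field with the law of $z$. Its Jacobian $J=\mathrm{Id}+\mathcal K$ satisfies, for every $\xi$,*

$$
0\le\mathcal K(x,x')\le k(x-x'),\qquad\int ke^{a|x|}\lesssim1,\qquad\|(1-\Pi_\delta)\mathcal K^*\|\lesssim\delta^{1/3},
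$$

*for some deterministic function $k$.*

**Proof –** For $0\le s\le s_0:=\sqrt{2T}$, set $z_s=s\varphi+\zeta$ and $b_s(\cdot)=\mathbb E[\varphi\,|\,z_s=\cdot]$. For a test function $\psi$,

$$
\frac d{ds}\mathbb E\psi(z_s)=\mathbb E\langle\nabla\psi(z_s),b_s(z_s)\rangle .
$$

By (2.1), $Db_s=s\Gamma$, where $\Gamma$ is the covariance of a tilt. So $b_s$ is globally Lipschitz, and its flow $\Psi$ from time $0$ to time $s_0$ transports the law of $z_0=\zeta$ to that of $z$.

Since $0\le\Gamma\le G$, the Dyson series for $J$ gives the first bound, with

$$
k=\sum_{j\ge1}\frac{T^j}{j!}G^{*j}.
$$

The second bound follows from Proposition 2.3.

Let $J_{s_0,s}$ be the Jacobian of the flow from $s$ to $s_0$. It is uniformly bounded on $L^2(\Lambda)$, and

$$
\mathcal K^*=\int_0^{s_0}s\,\Gamma\,J_{s_0,s}^*\,ds,
$$

with $\Gamma$ evaluated along the flow. The last bound follows from Lemma 2.4. $\rhd$

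### 4.2 – Proof of Theorem 1.3.

Normalize $F$ and $F'$, and set

$$
f=\widetilde F\circ\Psi,\qquad g=(\nabla\widetilde F)\circ\Psi,\qquad\text{so that}\quad Df=J^*g .
$$

Primed letters denote the same objects for $F'$. By (3.7), it suffices to estimate $\operatorname{Cov}(f,f')$.

An operator whose kernel is dominated by $\mathrm{Id}+k$ is bounded on $L^2(w^2dx)$ and on $L^2(w'^2dx)$. So (3.8) gives

$$
[\![w\,Df]\!]+[\![w^4g]\!]+[\![Dg]\!]\lesssim1,\tag{4.1}
$$

and likewise for $f'$ and $g'$. We introduce three parameters $\delta,\sigma,R$. The implicit constants below do not depend on them.

*1. Reduction to finitely many coordinates per unit area.* Let $\mathcal I$ be the set of $\delta$-cubes contained in $\{-3t\le x_1<3t\}$. For $j\in\mathcal I$, let $e_j$ be the normalized indicator of the cube and set $\xi_j=\langle e_j,\xi\rangle$. Denote by $\mathbb E_0$ the conditional expectation given $(\xi_j)_{j\in\mathcal I}$.

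The orthogonal complement of the $e_j$ is the orthogonal sum of three spaces.

- *Functions supported outside the cubes of $\mathcal I$.* By (4.1), the component of $Df$ there has size $O(e^{-3at})$.
- *Functions with zero mean on each cube, supported in the cubes of $\mathcal I$ outside $\{-t/2\le x_1<t/2\}$.* Write $Df=g+\mathcal K^*g$. On these cubes $w^4\ge e^{2at}$. By (4.1) and Lemma 4.1, the component of $Df$ has size $O(e^{-2at}+\delta^{1/3})$.
- *Functions with zero mean on each cube, supported in $\{-t/2\le x_1<t/2\}$.* Here $w'^4\ge e^{2at}$, so the component of $Df'$ has size $O(e^{-2at}+\delta^{1/3})$.

Using (3.5) in a basis adapted to this decomposition, we get

$$
|\operatorname{Cov}(f,f')-\operatorname{Cov}(\mathbb E_0f,\mathbb E_0f')|\lesssim e^{-2at}+\delta^{1/3}.\tag{4.2}
$$

*2. Smoothing the Jacobian.* Hermite expansions give

$$
\operatorname{Cov}(\mathbb E_0f,\mathbb E_0f')=\mathbb E\langle Df,\mathcal R\,Df'\rangle,\qquad
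\mathcal RX:=\sum_{j\in\mathcal I}e_j\,(1+\mathcal N)^{-1}\mathbb E_0\langle e_j,X\rangle .
$$

The operator $\mathcal R$ is symmetric, and $[\![\mathcal RX]\!]+[\![D\mathcal RX]\!]\le2[\![X]\!]$.

Set $J_\sigma=e^{-\sigma\mathcal N}J$, entry by entry. It is still dominated by $\mathrm{Id}+k$. Define

$$
v=J_\sigma^*g,\qquad v'=J_\sigma^*g' .
$$

For a random field $X$, apply the second bound of (3.6) to $U=\mathcal K(x',x)$ and to the product $g(x')X(x)$. Then integrate in $x$ and $x'$, using Young's inequality and (4.1). We obtain

$$
|\mathbb E\langle Df-v,X\rangle|\lesssim\sqrt\sigma\,\big([\![X]\!]+[\![DX]\!]\big).
$$

Using this bound twice gives

$$
\big|\operatorname{Cov}(\mathbb E_0f,\mathbb E_0f')-\mathbb E\langle v,\mathcal Rv'\rangle\big|\lesssim\sqrt\sigma .\tag{4.3}
$$

*3. The derivative of $v$ away from the diagonal.* Write $D_{x'}v(x)=p(x,x')+q(x,x')$, where

$$
p=J_\sigma^*\,\big((\nabla^2\widetilde F)\circ\Psi\big)\,J,\qquad
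q(x,x')=\int\Theta(y;x,x')\,g(y)\,dy,\qquad\Theta(y;x,x'):=D_{x'}J_\sigma(y,x).
$$

By (3.8), the first term carries a weight in both variables:

$$
[\![(w\otimes w)\,p]\!]\lesssim1 .\tag{4.4}
$$

The second term is concentrated near the diagonal. Indeed $J_\sigma=e^{\sigma}De^{-\sigma\mathcal N}\Psi$, so $\Theta$ is symmetric in $(x,x')$. The first bound of (3.6) gives, for every $\xi$,

$$
\|\Theta(y;x,\cdot)\|_{L^2}\le\sigma^{-1/2}k(y-x).
$$

If $|x-x'|>R/2$, then either $|y-x|>R/4$ or $|y-x'|>R/4$. In the first case take the $L^2$ norm in $x'$ first, and in the second case take it in $x$ first. Minkowski's and Young's inequalities then give

$$
[\![\mathbf 1_{|x-x'|>R/2}\;q]\!]\lesssim\sigma^{-1/2}\int_{|x|>R/4}k\lesssim\sigma^{-1/2}e^{-aR/4}=:\eta .\tag{4.5}
$$

*4. Conclusion.* Let $R\ge2$ be an integer. For $j\in\mathcal I$, let $\mathcal I_j$ be the set of cubes of $\mathcal I$ whose centre lies within distance $R$ of the centre of $j$. Let $P_j$ be the orthogonal projection onto the polynomials of degree at most $R$ in $(\xi_i)_{i\in\mathcal I_j}$. With $v_j=\langle e_j,v\rangle$, define

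$$
\mathcal LF:=(P_jv_j)_{j\in\mathcal I}.
$$

This map is linear in $F$ and commutes with the integer translations of $(x_2,x_3)$. It has a number $N$ of real components per unit square that depends only on $t,\delta,R$.

Suppose that $\mathcal LF=0$. We have

$$
\mathbb E\langle v,\mathcal Rv'\rangle=\sum_{j\in\mathcal I}\ \sum_{\alpha\text{ supported in }\mathcal I}\frac{(v_j)_\alpha(v'_j)_\alpha}{1+|\alpha|}.
$$

Only two kinds of multi-indices contribute: those with $|\alpha|>R$, and those involving a coordinate outside $\mathcal I_j$. By (3.5),

$$
|\mathbb E\langle v,\mathcal Rv'\rangle|\le\frac{[\![v]\!][\![v']\!]}R+\sum_{j\in\mathcal I}\sum_{i\in\mathcal I\setminus\mathcal I_j}[\![\partial_iv_j]\!]\,[\![\partial_iv'_j]\!].
$$

In the double sum, points of the cubes $i$ and $j$ are more than $R/2$ apart. Insert $Dv=p+q$ and $Dv'=p'+q'$, and use the Cauchy–Schwarz inequality.

Since $(w\otimes w)(w'\otimes w')\ge e^{2at}$ and the weights are comparable to constants on each cube, (4.4) bounds the contribution of $p$ and $p'$ by $O(e^{-2at})$. By (4.5), the other terms contribute $O(\eta+\eta^2)$. Combining this with (3.7), (4.2) and (4.3), we get

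$$
|\operatorname{Cov}(F,F')|\lesssim e^{-2at}+\delta^{1/3}+\sqrt\sigma+R^{-1}+\eta+\eta^2 .
$$

Choose $\delta$ and $\sigma$, and then $R$, so that each term is at most $e^{-2at}$. These choices do not depend on $n$, and the implicit constant does not depend on $t$. $\rhd$

## 5 – Euclidean invariance and the mass spectrum

Section 5.1 proves that $\nu$ is rotation invariant. Section 5.2 transfers Theorem 1.3 to the physical Hilbert space, and Section 5.3 concludes.

### 5.1 – Rotation invariance.

We use the following weak coupling result.

**(F4)** *Given $\lambda$, there are arbitrarily large $\mu'$ for which $\lim_{L\to\infty}\lim_{\varepsilon\to0}\nu^{\mu'}_{\varepsilon,L}$ exists and is invariant under all isometries.*

After a rescaling that trades a large mass for a small coupling, this is [DHYZ, Theorem 2.18] combined with the convergence of the lattice approximation on a torus [Pa, HM]. We propagate it to the whole phase by keeping the mass large outside a ball, an idea that goes back to the weak coupling boundary conditions of Glimm & Jaffe.

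**Proposition 5.1 –** *The measure $\nu$ is invariant under all isometries.*

**Proof –** Translation invariance follows from the lattice symmetries and Proposition 2.3. Choose $\mu'=\mu+T$ as in (F4), with $T\ge T_1$, and call $\nu'$ the corresponding limit. We may take $\varepsilon_n$ so small that $\nu'_n:=\nu^{\mu'}_{\varepsilon_n,L_n}$ converges to $\nu'$. Write $\mathbb E'$ for the expectation under $\nu'_n$. Fix a radial function $\chi\in C_c^\infty(\mathbb R^3;[0,1])$. In steps 1 and 2, constants may depend on $\chi$.

*1. The Wick square is a function of the field.* Let $\rho$ be convolution by a smooth radial mollifier of width $\delta$, normalized on the lattice. Set

$$
Y=\tfrac12\int\chi\,(\varphi-\rho\varphi)^2,\qquad B=\sqrt\chi\,(1-\rho)(-\Delta)^{-1}(1-\rho)\sqrt\chi .
$$

Let $\omega$ be the symbol of $-\Delta$. For $n$ large, the function $(1-\widehat\rho)^2/\omega$ has $L^2$ norm $O(\delta^{1/2})$ on the dual lattice. Hence $\|B\|_{HS}\lesssim\delta^{1/2}$.

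Write $e^Y$ as a Gaussian average of exponentials of linear forms and apply (F3). For small $\delta$, this gives

$$
\mathbb E'e^Y\le\det(1-B)^{-1/2}\le\exp\big(\tfrac12\operatorname{Tr}B+\|B\|_{HS}^2\big).
$$

On the other hand,

$$
\operatorname{Tr}B-2\,\mathbb E'Y=\Big(\int\chi\Big)\,L^{-3}\sum_{p\ne0}\frac{(1-\widehat\rho)^2}{\omega}\,(1-\omega\widehat G_T).
$$

The function $1-\omega\widehat G_T=T\widehat C_T-\omega(\widehat G_T-\widehat C_T)$ is bounded in $L^2$ by Proposition 2.2. So the last expression is $O(\delta^{1/2})$.

The centred variable $\bar Y=Y-\mathbb E'Y$ therefore satisfies $\mathbb E'[e^{\bar Y}-1-\bar Y]\lesssim\delta^{1/2}$. It tends to $0$ in probability with $\delta$, uniformly in large $n$.

Now set $U_n=\frac T2\int\chi(\varphi^2-G_T(0))$. The difference $U_n-T\bar Y$ is the centred version of

$$
\frac T2\int\chi\,\big(2\varphi\,\rho\varphi-(\rho\varphi)^2\big).
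$$

This quadratic form has a smooth, compactly supported kernel, whose limit is rotation invariant. It follows that $(\varphi,U_n)$ converges in law under $\nu'_n$ to $(\varphi,U)$, where $\varphi\sim\nu'$ and $U$ is a rotation invariant function of $\varphi$.

*2. Lowering the mass in a ball.* Let $\nu_n^\chi\propto e^{U_n}\nu'_n$. This is the tilt of $\nu_n$ with $V=T(1-\chi)$ and $h=0$. By Jensen's inequality, (F2) and Proposition 2.3,

$$
0\le\log\mathbb E'e^{U_n}\le\mathbb E_{\nu_n^\chi}U_n\le\tfrac T2\big(G(0)-G_T(0)\big)\int\chi\lesssim1 .
$$

Thus $\mathbb E'[U_ne^{U_n}]$ is bounded, and the variables $e^{U_n}$ are uniformly integrable. So $\nu_n^\chi$ converges to the normalization of $e^U\nu'$, which is rotation invariant. Laplace transforms also converge, by (F2).

*3. Removing the ball.* Let $f\ge0$ be a test function, and consider a zero-field tilt with any potential. By Griffiths' inequality, adding the field $f$ increases the expectation of $\varphi(x)^2$. By (F2), it does not increase the variance of $\varphi(x)$, and it creates a mean between $0$ and $Gf(x)$. So the increase is at most $(Gf(x))^2$.

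Differentiating along the potentials $sT(1-\chi)$, $0\le s\le1$, we obtain

$$
0\le\log\mathbb E_{\nu_n}e^{\varphi(f)}-\log\mathbb E_{\nu_n^\chi}e^{\varphi(f)}\le\frac T2\int(1-\chi)(Gf)^2 .
$$

By Proposition 2.3, the right-hand side is small, uniformly in $n$, when $\chi=1$ on a large ball. Hence $\mathbb E_\nu e^{\varphi(f)}$ is rotation invariant for $f\ge0$, and for all $f$ by analyticity. $\rhd$

Reflection positivity passes from $\nu_n$ to $\nu$. The regularity and clustering axioms follow from (F1), (F2) and Proposition 2.3. So $\nu$ defines a Wightman theory [GJ2, Chapters 6 and 19], with Hilbert space $\mathcal H$, vacuum $\Omega$, Hamiltonian $\mathsf H$ and mass operator $\mathsf M$.

### 5.2 – A bound on the multiplicity.

Let $\theta$ be the reflection $x_1\mapsto-x_1$, and let $\tau$ denote translations. Consider smooth cylinder functions $A$ that are bounded, have bounded gradient, and whose test functions are supported in $\{x_1<0\}$. Their centred versions define vectors $[A]$ which span a dense subspace of $\Omega^\perp$. For real $A,B$ and $z\in\mathbb R^2$,

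$$
\langle[A],e^{-t\mathsf H}\tau_z[B]\rangle=\operatorname{Cov}_\nu(A,\tau_{(t,z)}\theta B).\tag{5.1}
$$

By (F1) and Proposition 2.3, this is $O(e^{-a\max(t,|z|)})$ for every $a<m$. The same bound holds on the lattice, uniformly in $n$.

For vectors $v_1,\dots,v_l\in\Omega^\perp$, let $\mathsf S_t(p)$, $p\in\mathbb R^2/2\pi\mathbb Z^2$, be the Hermitian matrix whose Fourier coefficients are

$$
\langle v_i,e^{-t\mathsf H}\tau_zv_j\rangle,\qquad z\in\mathbb Z^2 .
$$

For vectors of the form $[A]$ it is continuous in $p$. The total mass of a spectral measure is at most $\|v_i\|\|v_j\|$. So, by density, $\mathsf S_t$ exists in $L^1$ for arbitrary vectors and depends continuously on them.

**Proposition 5.2 –** *For every $E<2m$ there are $t>0$, $\gamma<e^{-Et}$ and $N$ with the following property. For any finite family in $\Omega^\perp$ and almost every $p$, the matrix $\mathsf S_t(p)-\gamma\,\mathsf S_0(p)$ has at most $N$ positive eigenvalues.*

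**Proof –** Choose $a<m$ with $2a>E$. Then choose $t$ such that $\gamma:=2Ke^{-2at}<e^{-Et}$, with $K$ and $N$ as in Theorem 1.3. The conclusion is stable under limits of matrices, so we may assume $v_i=[A_i]$.

Take $p_n\in\frac{2\pi}{L_n}\mathbb Z^2$ converging to $p$. For $c\in\mathbb C^l$, set

$$
A=\frac1{L_n}\sum_{z\in\mathbb Z^2/L_n\mathbb Z^2}e^{-ip_n\cdot z}\,\tau_z\sum_ic_i\,(A_i-\mathbb E_{\nu_n}A_i).
$$

The uniform decay of covariances shows that $A$ is bounded in $L^2(\nu_n)$. It also shows that, for $s\in\{0,t\}$,

$$
\mathbb E_{\nu_n}[\bar A\;\tau_{(s,0)}\theta A]\longrightarrow\langle c,\mathsf S_s(p)c\rangle .\tag{5.2}
$$

We now replace $A$ by a function of one slice. Let $M$ be its conditional expectation given the field on $\{0\le x_1\le L_n/2\}$. Let $F$ be its conditional expectation given the slice $\{x_1=0\}$.

As the interaction is between nearest neighbours, $M$ depends only on the slices $0$ and $L_n/2$. Condition on the slice $0$. Then $\operatorname{Var}M=\operatorname{Cov}(A,M)$, and $A$ and $M$ depend on sets at distance $L_n/2-O(1)$. Hence (3.4), with $S_0=0$, gives

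$$
\|M-F\|_{L^2(\nu_n)}\to0 .
$$

The function $\tau_{(s,0)}\theta A$ depends only on $\{0\le x_1\le L_n/2\}$. Its conditional expectation given $\{s-L_n/2\le x_1\le s\}$ is $\tau_{(s,0)}\theta M$. Since $\theta F=F$, the left-hand side of (5.2) equals

$$
\mathbb E_{\nu_n}[\bar F\,\tau_{(s,0)}F]+o(1),
$$

uniformly for bounded $c$.

Integer translations multiply $F$ by a character. So $\mathcal LF$ is determined by its $N$ components over one unit square, and it vanishes for $c$ in a subspace of codimension at most $N$. For such $c$, Theorem 1.3 applied to real and imaginary parts gives

$$
|\mathbb E_{\nu_n}[\bar F\,\tau_{(t,0)}F]|\le\gamma\,\mathbb E_{\nu_n}|F|^2 .
$$

By (5.2), the matrix $\mathsf S_t(p)-\gamma\mathsf S_0(p)$ cannot be positive definite on a subspace of dimension $N+1$. $\rhd$

### 5.3 – Proof of Theorem 1.1 and Corollary 1.2.

The decay of (5.1) gives $\mathsf H\ge m$ on $\Omega^\perp$. By Lorentz invariance, $\mathsf M\ge m$ there. The Källén–Lehmann representation reads

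$$
G_\infty(x)=\int\frac{e^{-Mr}}{4\pi r}\,\varrho(dM),
$$

where $\varrho$ is a positive measure carried by the mass spectrum. This measure is non-zero, because $G\ge G_T$ and Proposition 2.2 applies to $G_T$. Comparing with the definition of $m$, we get $m=\min\operatorname{supp}\varrho<\infty$. This proves (a).

Let $E<E'<2m$, and take $t,\gamma,N$ from Proposition 5.2 applied to $E'$. By Wigner's classification, the space of states with mass in $(0,E]$ has the form $L^2(\mathbb R^2,dp)\otimes\mathfrak k$. The spatial momentum acts as multiplication by $p$, the mass and spin act on $\mathfrak k$, and $\mathsf H=(p^2+\mathsf M^2)^{1/2}$.

Let $B\subset(-\pi,\pi)^2$ be a centred ball on which $p^2+E^2<E'^2$. Suppose that $\mathfrak k$ contains orthonormal vectors $k_0,\dots,k_N$, and set $v_i=\mathbf 1_B\otimes k_i$. For almost every $p\in B$, the matrix $\mathsf S_0(p)$ is a positive multiple of the identity, and

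$$
\mathsf S_t(p)\ge e^{-E't}\,\mathsf S_0(p).
$$

So $\mathsf S_t(p)-\gamma\mathsf S_0(p)$ has $N+1$ positive eigenvalues, which contradicts Proposition 5.2. Thus $\dim\mathfrak k\le N$, and (b) follows.

The point $m$ belongs to the support of $\varrho$ and is isolated in the mass spectrum. Hence $Z:=\varrho(\{m\})>0$, and the rest of $\varrho$ is carried by $[m',\infty)$ for some $m'>m$. This gives the asymptotics in Corollary 1.2. The field therefore couples the vacuum to an isolated mass hyperboloid, which is the hypothesis of the Haag–Ruelle theorem [Ru]. $\rhd$

## A – The propagator at large mass

We prove Proposition 2.2 by a weighted version of the bootstrap of Brydges, Fröhlich & Sokal [BFS]. In this appendix, $\|\cdot\|_p$ for finite $p$ denotes the norm of $L^p(\varpi\,dx)$, where

$$
\varpi(x)=(1+\sqrt S|x|)^2e^{\kappa|x|}.
$$

This weight is submultiplicative. The Dirac mass on the lattice is denoted by $\delta_0$.

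**Free estimates.** Write $C_S=\int_0^\infty e^{-S\tau}e^{\tau\Delta}d\tau$. For $S$ large, the usual bounds on the lattice heat kernel and its gradient give, uniformly in $\varepsilon$ and $L$,

$$
\|C_S\|_p\lesssim S^{\frac12-\frac3{2p}}\quad(1\le p<3),\qquad C_S(z)\lesssim|z|^{-1},\qquad|C_S(0)-c_\varepsilon|+\Big|\int C_S^3-c'_\varepsilon\Big|\lesssim\sqrt S,
$$

$$
\|C_S(\cdot-z)-C_S\|_p\lesssim S^{\frac12-\frac3{2p}}(\sqrt S|z|)^{1/4}\varpi(z)\qquad(p=1,2).
$$

The first two bounds imply

$$
\int C_S^3(z)(\sqrt S|z|)^{1/4}\varpi(z)\,dz\lesssim S^{1/8}\|C_S\|_{11/4}^{11/4}\lesssim1 .
$$

Therefore the renormalized cube of the propagator satisfies

$$
\Big\|C_S*\Big(C_S^3-\delta_0\int C_S^3\Big)\Big\|_p\lesssim S^{\frac12-\frac3{2p}}\qquad(p=1,2).\tag{A.1}
$$

**The Schwinger–Dyson equation.** Set $Q=G_S\,(G_S^2*G_S^2)$. For the zero-field tilt with $V=S$, the skeleton inequalities ([BFS]; see also [BD, Section 4]) state that

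$$
0\le R(x):=\mathbb E[\varphi(x)^3\varphi(0)]-3G_S(0)G_S(x)+6\lambda\,G_S^3*G_S(x)\le54\lambda^2\,Q*G_S(x).
$$

Integration by parts gives

$$
\mathcal E:=G_S-C_S=\mathcal A*G_S-\lambda\,C_S*R,
$$

where

$$
\mathcal A=C_S*\Big(-\big(\mu+3\lambda(G_S(0)-c_\varepsilon)\big)\delta_0+6\lambda^2(G_S^3-c'_\varepsilon\delta_0)\Big).
$$

**The bootstrap.** Set

$$
\mathcal X=S^{-1/2}\|\mathcal E\|_\infty+S\|\mathcal E\|_1,\qquad M=1+\mathcal X .
$$

Interpolation gives $\|G_S\|_p\lesssim MS^{\frac12-\frac3{2p}}$ for $1\le p<3$. It follows that

$$
|G_S(0)-c_\varepsilon|\lesssim M\sqrt S,\qquad
\|G_S^3-C_S^3\|_1\lesssim\|\mathcal E\|_\infty\big(\|G_S\|_2^2+\|C_S\|_2^2\big)\lesssim M^3 .
$$

Split $\varpi=\varpi^{2/5}\varpi^{3/5}$ between the two factors of $Q$. Hölder's and Young's inequalities give

$$
\|Q\|_1\le\|G_S\|_{5/2}^5\lesssim M^5S^{-1/2}.
$$

With (A.1), we obtain

$$
\|\mathcal A\|_p+\|C_S*Q\|_p\lesssim M^5S^{1-\frac3{2p}}\qquad(p=1,2).
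$$

Convolving with $G_S$ yields

$$
\|\mathcal E\|_1\lesssim M^6S^{-3/2},\qquad\|\mathcal E\|_\infty\lesssim M^6 .
$$

So $\mathcal X\le KS^{-1/2}(1+\mathcal X)^6$.

This inequality holds with the same $K$ when $(\lambda,\mu)$ is replaced by $(s\lambda,s\mu)$, for $0\le s\le1$. On a fixed lattice, $\mathcal X$ is continuous in $s$ and vanishes at $s=0$. For $S$ large the inequality excludes the value $\mathcal X=1$, so $\mathcal X<1$ for all $s$. This proves the first two bounds of Proposition 2.2.

By (F3), the Fourier transform of $\Delta G_S$ is bounded by $1$ in modulus, and so is that of $\Delta C_S$. Hence the unweighted $L^2$ norm of $\Delta\mathcal E$ is at most

$$
\|\mathcal A\|_2+\lambda\|R\|_2\lesssim S^{1/4}.
$$

Finally, (2.2) follows from the first bound, from $\int C_S=S^{-1}$ and from $\|C_S\|_1\lesssim S^{-1}$. $\rhd$
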